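\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\FI}{F\textnormal{-Isoc}}
\newcommand{\E}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\begin{document}
\title{Purity for overconvergence on singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p>0$, and let $X$ be a smooth dense open subset of a $k$-variety $Y$. We prove that a convergent $F$-isocrystal on $X$ is overconvergent along $Y\setminus X$ as soon as it is so outside a closed subset of codimension at least two in $Y$. This was known, by a theorem of Shiho, when $Y$ is smooth and $Y\setminus X$ is a simple normal crossings divisor. We put no condition on the singularities of $Y$ or of the boundary.

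We then show that every convergent $F$-isocrystal is overconvergent on a variety swept out by complete curves through a point. This applies to the moduli spaces of curves of genus $g\geq 3$, to those of abelian varieties of dimension $g\geq 2$, and to their universal families. We deduce a strengthening of the de Jong--Oort purity theorem for Newton polygons on varieties, and we end with examples showing the limits of these results.
\end{abstract}

\tableofcontents

\section*{Introduction}

We fix a perfect field $k$ of characteristic $p>0$. A \emph{variety} is an integral separated $k$-scheme of finite type. Let $Y$ be a variety and $X\subset Y$ a smooth dense open subset. Berthelot attaches to this pair the category $\FI(X,Y)$ of $F$-isocrystals on $X$ which are overconvergent along $Y\setminus X$. For $Y=X$ one gets the category $\FI(X)$ of convergent $F$-isocrystals, and for $Y$ proper the category $\FI^\dagger(X)$ of overconvergent ones. The first receives the $p$-divisible groups on $X$ and the $p$-adic representations of $\pi_1(X)$. The second is where finiteness of cohomology, semistable reduction and the theory of weights are available. Given a closed subset $Z\subset Y$ of codimension at least two, the \emph{purity problem for overconvergence} asks whether the restriction functor
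\begin{equation}\label{res}
\FI(X,Y)\longrightarrow \FI(X\setminus Z,\,Y\setminus Z)
\end{equation}
is an equivalence.

For smooth $Y$, this problem has been studied by Tsuzuki, Kedlaya and Shiho. Tsuzuki \cite{Ts02} proposed such a statement in view of the unit-root case, where it comes from the Zariski--Nagata theorem. Kedlaya \cite[Proposition 5.3.3]{K07} proved that an isocrystal extends across a subset of codimension at least two of a smooth variety, provided that it is already overconvergent along that subset. Shiho \cite{Sh} then proved that (\ref{res}) is an equivalence when $Y$ is smooth and $Y\setminus X$ is a simple normal crossings divisor. To our knowledge this is the strongest earlier result; see \cite[\S 5]{K22} for a survey.

One cannot pass from this case to the general one by resolving singularities. A resolution creates divisors above $Z$, and the hypothesis says nothing along them. Moreover the Zariski--Nagata theorem fails at singular points, so that an $F$-isocrystal may really be ramified along these divisors. Our main result is that overconvergence is nevertheless decided in codimension one.

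\medskip
\noindent\textbf{Theorem \ref{main}.} \textsl{Let $Y$ be a variety, $X\subset Y$ a smooth dense open subset, and $Z\subset Y$ a closed subset of codimension at least two. Then (\ref{res}) is an equivalence of categories.}
\medskip

The analytic input of the proof is Shiho's theorem, which we only need for smooth boundaries. We construct, locally on $Y$, a finite morphism to $\A^d$ which is \'etale outside one hyperplane and which sends the boundary and the singular locus into that hyperplane. This is a variant of Kedlaya's covers of projective space \cite{K05}, and the method of pushing isocrystals forward along such covers is also taken from his work \cite{K06}. A finite morphism preserves the codimension of $Z$, which a resolution does not.

In particular $\FI^\dagger(X)=\FI(X)$ whenever $X$ has a compactification with boundary of codimension at least two, for instance when $X$ is the smooth locus of a proper normal variety. Our second result replaces this hypothesis by a condition on $X$ alone. We say that $X$ has \emph{property} (C) if a complete curve, defined over some extension of $k$, joins the generic point of $X$ to a complete subvariety of $X$ (Definition \ref{defC}).

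\medskip
\noindent\textbf{Theorem \ref{curves}.} \textsl{Let $X$ be a variety with property \textnormal{(C)}, possibly singular. Then $\FI^\dagger(X)\to\FI(X)$ is an equivalence of categories.}
\medskip

On moduli spaces, this is an analogue of Koecher's principle: the growth condition at infinity is automatic. Let $\mathcal A_g[n]$ and $\mathcal M_g[n]$ denote the moduli spaces of principally polarized abelian varieties and of smooth curves, with level $n$ structure.

\medskip
\noindent\textbf{Corollary \ref{moduli}.} \textsl{Let $n\geq 3$ be prime to $p$, and assume that $k$ contains the $n$-th roots of unity. Let $S$ be a connected component of $\mathcal A_g[n]$ with $g\geq 2$, or of $\mathcal M_g[n]$ with $g\geq 3$. Let $X$ be a variety with a proper surjective morphism to $S$. Then every convergent $F$-isocrystal on $X$ is overconvergent.}
\medskip

Purity for overconvergence also has a consequence for Newton polygons. De Jong and Oort \cite{dJO} proved that they jump in codimension one. We show that the jumping locus cannot be contracted.

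\medskip
\noindent\textbf{Theorem \ref{newton}.} \textsl{Let $g:X\to Y$ be a proper, surjective and generically finite morphism of varieties, with $X$ smooth. Let $\E\in\FI(X)$, and let $J\subset X$ be the locus where the Newton polygon of $\E$ differs from the generic one. Then every irreducible component of $g(J)$ has codimension one in $Y$.}
\medskip

Section \ref{s1} collects the facts that we use about $F$-isocrystals and proves Theorem \ref{main}. Section \ref{s2} treats property (C) and the moduli spaces. Section \ref{s3} contains Theorem \ref{newton}, with applications to $p$-divisible groups, $p$-adic representations and $L$-functions. In section \ref{s4} we show that the bounds on $g$ in Corollary \ref{moduli} are sharp, and we examine a wild quotient singularity. Frobenius structures are used throughout, and we make no claim about isocrystals without them.

\section{Overconvergence in codimension one}\label{s1}

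\subsection{Convergent and overconvergent $F$-isocrystals}

Isocrystals are taken over $W(k)[1/p]$, and $F$ is the absolute Frobenius. We refer to \cite{Ber,LS} for the definitions. The categories $\FI(X,Y)$ are abelian, and morphisms of pairs induce exact pull-back functors. This includes morphisms which are semilinear for a power of the Frobenius of $k$.

We use the following known facts. In all of them, $U\subset X\subset Y$ are dense open immersions of varieties and $X$ is smooth.

\begin{enumerate}
\item[(F1)] Objects and morphisms of $\FI(X,Y)$ glue along Zariski open coverings of $Y$ \cite[\S 2.3]{Ber}.
\item[(F2)] If a proper birational morphism $Y'\to Y$ is an isomorphism over $X$, then $\FI(X,Y)\to\FI(X,Y')$ is an equivalence \cite[Th\'eor\`eme 2.3.5]{Ber}.
\item[(F3)] The functors $\FI(X,Y)\to\FI(X)$ and $\FI(X,Y)\to\FI(U,Y)$ are fully faithful \cite[Theorem 4.2.1]{K08}, \cite[Theorem 5.2.1]{K07}.
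\item[(F4)] An object of $\FI(X)$ and an object of $\FI(U,Y)$ which are isomorphic in $\FI(U,X)$ are the restrictions of an object of $\FI(X,Y)$ \cite[Proposition 5.3.7]{K07}.
\item[(F5)] If $\E\in\FI(X)$, every subobject of its image in $\FI(U,X)$ comes from a subobject of $\E$ \cite[Proposition 5.3.1]{K07}.
\item[(F6)] Let $g:Y'\to Y$ be a finite surjective morphism which is \'etale over $X$, and let $X'=g^{-1}(X)$. There is a direct image $g_*:\FI(X',Y')\to\FI(X,Y)$, compatible with the direct image $g_*:\FI(X')\to\FI(X)$ \cite[\S 5.1]{Ts02}.
\end{enumerate}

The references for (F4) and (F5) concern the underlying isocrystals; the Frobenius structures extend by \cite[Theorem 5.2.1]{K07}.

In the situation of (F6), every $\E'\in\FI(X')$ is a direct summand of $g^*g_*\E'$, because the diagonal is open and closed in $X'\times_XX'$. Also, every $\E\in\FI(X)$ is a direct summand of $g_*g^*\E$, by means of the trace divided by $\deg g$.

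The last ingredient is the following theorem.

\begin{thm}[Shiho {\cite[Theorem 3.1]{Sh}}]\label{shiho}
Let $Y$ be a smooth variety, $X$ the complement of a possibly empty simple normal crossings divisor, and $Z\subset Y$ a closed subset of codimension at least two. Then (\ref{res}) is an equivalence.
\end{thm}

\subsection{Overconvergence on a model}

It is convenient to make overconvergence depend only on the generic point of $X$.

\begin{defi}
Let $X$ be a smooth variety and $\E\in\FI(X)$. A \textbf{model} of $X$ is a variety $Y$ together with a $k$-isomorphism $k(Y)\simeq k(X)$. We say that $\E$ is \textbf{overconvergent on $Y$} if, for some dense open subset $U$ common to $X$ and $Y$, the object $\E|_U$ is in the essential image of $\FI(U,Y)$.
\end{defi}

Thus $\E$ is always overconvergent on the open subsets of $X$. In the next lemma, inverse and direct images are formed over sufficiently small dense open subsets.

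\begin{lem}\label{formal}
Let $\E\in\FI(X)$ and let $Y$ be a model of $X$.
\begin{enumerate}
\item[(a)] If the condition in the definition holds for one $U$, it holds for every $U$. In particular, $\E$ is overconvergent on a proper model if and only if it comes from $\FI^\dagger(X)$.
\item[(b)] Overconvergence on $Y$ is local for the Zariski topology of $Y$, and it passes to direct summands.
\item[(c)] Let $g:Y'\to Y$ be a dominant morphism of varieties. If $\E$ is overconvergent on $Y$, then $g^*\E$ is overconvergent on $Y'$. The converse holds if $g$ is proper and birational.
\item[(d)] Let $\pi:Y\to V$ be a finite, surjective and generically \'etale morphism of varieties. Then $\E$ is overconvergent on $Y$ if and only if $\pi_*\E$ is overconvergent on $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The condition clearly survives when $U$ shrinks. Conversely, let $U'\subset U$, and suppose that $\E|_{U'}$ comes from $\E'\in\FI(U',Y)$. The images of $\E|_U$ and $\E'$ in $\FI(U',U)$ become isomorphic in $\FI(U')$, so they are isomorphic by (F3). By (F4), $\E|_U$ comes from $\FI(U,Y)$. The last assertion follows because $\FI^\dagger(U)$ does not depend on the compactification.

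(b) Fix $U$, and let $(Y_i)$ be a covering of $Y$ by nonempty open subsets on which $\E$ is overconvergent. By (a), $\E|_{U\cap Y_i}$ comes from an object of $\FI(U\cap Y_i,Y_i)$. By (F3), the identity of $\E$ gives isomorphisms between these objects on the overlaps, and they satisfy the cocycle condition. We conclude by (F1). For summands, an idempotent of $\E|_U$ lifts to $\FI(U,Y)$ by (F3), and we take its image.

(c) The first assertion is functoriality, and the second is (F2).

(d) The direct implication is (F6). If $\pi_*\E$ is overconvergent on $V$, then $\pi^*\pi_*\E$ is overconvergent on $Y$ by (c). So is its direct summand $\E$, by (b).
\end{proof}

\subsection{Covers branched along one hyperplane}

Kedlaya \cite{K05} maps a projective variety onto $\PP^d$ with branching only at infinity. We need a local statement, since our isocrystals need not be overconvergent at the infinity of $Y$. As in his construction, the point is that $p$-th powers are constants for the differential.

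\begin{prop}\label{cover}
Let $Y$ be an affine variety of dimension $d\geq 1$, and let $B\subsetneq Y$ be a closed subset. Let $H\subset\A^d$ be the hyperplane where the first coordinate vanishes. There is a finite surjective morphism $\pi:Y\to\A^d$ which is \'etale over $\A^d\setminus H$ and satisfies $\pi(B)\subset H$.
\end{prop}

\begin{proof}
Write $Y=\Spec A$. Since $k$ is perfect, there are $g_1,\dots,g_d\in A$ whose differentials form a basis of $\Omega^1_{k(Y)/k}$. After enlarging $B$, we may assume that $B$ is nonempty, that $Y\setminus B$ is smooth, and that the $dg_i$ form a basis of $\Omega^1_{Y/k}$ on $Y\setminus B$.

Embed $Y$ in an affine space, let $\overline Y$ be its projective closure, and let $R$ be the homogeneous coordinate ring of $\overline Y$. It is a graded domain of dimension $d+1$, and $A=R/(x_0-1)$ for an element $x_0$ of degree one. Lift each $g_i$ to a homogeneous element $G_i\in R$.

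The irreducible components of $\overline Y\setminus Y$ have dimension $d-1$. The closure $\overline B$ has dimension at most $d-1$ and has no component at infinity, so it contains none of them. By homogeneous prime avoidance, there is a homogeneous $H_1\in R$ of positive degree which vanishes on $\overline B$ and on no component of $\overline Y\setminus Y$. Then $\dim R/(x_0,H_1)=d-1$, and we can complete $x_0,H_1$ to a homogeneous system of parameters $x_0,H_1,\dots,H_d$. Replacing the $H_i$ by powers, we may assume that
\[
m_i:=p\deg H_i-\deg G_i>0\qquad(1\leq i\leq d).
\]
Define homogeneous elements
\[
F_1=H_1^p\,(H_1^p+x_0^{m_1}G_1),\qquad F_i=H_i^p+x_0^{m_i}G_i\quad(2\leq i\leq d).
\]
Modulo $x_0$, each $F_i$ is a power of $H_i$. Hence $x_0,F_1,\dots,F_d$ is again a homogeneous system of parameters, and $R$ is finite over $k[x_0,F_1,\dots,F_d]$.

Let $f_i$ and $h_i$ be the images of $F_i$ and $H_i$ in $A$. The morphism $\pi=(f_1,\dots,f_d)$ is finite, and it is surjective for dimension reasons. We have
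\[
f_1=h_1^p(h_1^p+g_1),\qquad df_1=h_1^p\,dg_1,\qquad df_i=dg_i\quad(2\leq i\leq d).
\]
Since $h_1$ vanishes on $B$, we get $\pi(B)\subset H$. On the open subset where $f_1$ is invertible, $h_1$ is invertible too. This subset therefore avoids $B$, and the $df_i$ form a basis of $\Omega^1_{Y/k}$ on it. So $\pi$ is \'etale there.
\end{proof}

\subsection{The purity theorem}

\begin{prop}\label{key}
Let $X$ be a smooth variety, $\E\in\FI(X)$, and $Y$ a model of $X$. Let $Z\subset Y$ be a closed subset of codimension at least two. If $\E$ is overconvergent on $Y\setminus Z$, then it is overconvergent on $Y$.
\end{prop}

\begin{proof}
By Lemma \ref{formal}(b) we may assume that $Y$ is affine. We may also assume that $d=\dim Y\geq 2$, since otherwise $Z$ is empty. Let $U$ be a dense open subset common to $X$ and $Y\setminus Z$. Apply Proposition \ref{cover} with $B=Y\setminus U$. Then $\pi^{-1}(\A^d\setminus H)$ is contained in $U$ and is finite \'etale over $\A^d\setminus H$. We obtain an object
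\[
\pi_*\E\in\FI(\A^d\setminus H).
\]

The set $Z'=\pi(Z)$ is closed, is contained in $H$, and has dimension at most $d-2$. By assumption, $\E$ is overconvergent on $\pi^{-1}(\A^d\setminus Z')\subset Y\setminus Z$. By Lemma \ref{formal}(d) and (a), $\pi_*\E$ comes from $\FI(\A^d\setminus H,\,\A^d\setminus Z')$.

Now $\A^d$ is smooth and $H$ is a smooth divisor. Theorem \ref{shiho} shows that $\pi_*\E$ comes from $\FI(\A^d\setminus H,\,\A^d)$. A second application of Lemma \ref{formal}(d) shows that $\E$ is overconvergent on $Y$.
\end{proof}

\begin{thm}\label{main}
Let $Y$ be a variety, $X\subset Y$ a smooth dense open subset, and $Z\subset Y$ a closed subset of codimension at least two. Then
\[
\FI(X,Y)\longrightarrow\FI(X\setminus Z,\,Y\setminus Z)
\]
is an equivalence of categories.
\end{thm}

\begin{proof}
By (F3), both categories embed fully faithfully in $\FI(X\setminus Z)$. Hence the functor is fully faithful.

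Let $\E_0$ be an object of the target. By Theorem \ref{shiho} with empty boundary, its image in $\FI(X\setminus Z)$ extends to an object $\E\in\FI(X)$. This object is overconvergent on $Y\setminus Z$, hence on $Y$ by Proposition \ref{key}. By Lemma \ref{formal}(a), it comes from an object of $\FI(X,Y)$. The restriction of that object is isomorphic to $\E_0$ by (F3).
\end{proof}

\begin{cor}\label{small}
Let $X$ be a smooth open subset of a variety $Y$, whose complement has codimension at least two. Then $\FI(X,Y)\to\FI(X)$ is an equivalence. If $Y$ is proper, every convergent $F$-isocrystal on $X$ is overconvergent.
\end{cor}

\begin{proof}
Take $Z=Y\setminus X$.
\end{proof}

\section{Varieties swept out by complete curves}\label{s2}

\subsection{Preliminaries}

\begin{defi}\label{defC}
A variety $X$ has \textbf{property (C)} if there exist an algebraically closed extension $\Omega$ of $k$, a connected smooth projective curve $C$ over $\Omega$, a dominant $k$-morphism $e:C\to X$, and a point $\sigma\in C(\Omega)$ such that the closure of $e(\sigma)$ in $X$ is proper over $k$.
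\end{defi}

For example, suppose that a family of irreducible complete curves in $X$, all passing through a fixed closed point, covers a dense subset. Its geometric generic member, once normalized, shows that $X$ has property (C).

\begin{lem}\label{stab}
Let $f:X'\to X$ be a dominant morphism of varieties.
\begin{enumerate}
\item[(a)] If $X'$ has property \textnormal{(C)}, so does $X$.
\item[(b)] If $f$ is proper and $X$ has property \textnormal{(C)}, so does $X'$.
\item[(c)] If $X$ is open in a projective variety $Y$, with complement of codimension at least two, then $X$ has property \textnormal{(C)}.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Compose $e$ with $f$.

(b) Choose a point of $C\times_XX'$ lying above the generic points of both factors, and let $V$ be its reduced closure. Then $V$ is integral and proper over $\Omega$, and it maps onto $C$. Let $y\in V(\Omega)$ lie above $\sigma$, and let $\Omega'$ be an algebraic closure of $\Omega(V)$. The point $y$ and the generic point of $V$ define two closed points of the integral scheme $V_{\Omega'}$. They lie on an irreducible curve \cite[\S 6, Lemma]{Mu}, whose normalization dominates $X'$. The image of $y$ in $X'$ lies in the inverse image of the closure of $e(\sigma)$, which is proper.

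(c) We may assume that $d=\dim Y\geq 1$. Choose a finite surjective morphism $\pi:Y\to\PP^d$, put $Z=\pi(Y\setminus X)$, and choose a $\bar k$-point $y$ outside $Z$. The union of the lines through $y$ which meet $Z$ has dimension at most $d-1$. So the line joining $y$ to a geometric generic point avoids $Z$, and $\PP^d\setminus Z$ has property (C). By (b), so does $\pi^{-1}(\PP^d\setminus Z)$. This is a dense open subset of $X$, and we conclude by (a).
\end{proof}

\begin{lem}\label{descent}
Let $f:X'\to X$ be a dominant morphism of smooth varieties, and let $\E\in\FI(X)$. If $f^*\E$ comes from $\FI^\dagger(X')$, then $\E$ comes from $\FI^\dagger(X)$.
\end{lem}

\begin{proof}
By Lemma \ref{formal}(a), we are free to shrink all the varieties. Replace $X'$ by the smooth locus of the closure of a closed point of the generic fiber. Then $k(X')/k(X)$ is finite, and it suffices to treat the separable and the purely inseparable cases.

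In the separable case, let $Y$ be a proper model of $X$, and $Y'$ its normalization in $k(X')$. Since $f^*\E$ is overconvergent on $Y'$, Lemma \ref{formal}(d) shows that $f_*f^*\E$ is overconvergent on $Y$. So is its direct summand $\E$.

In the purely inseparable case, we have $k(X')^{p^n}\subset k(X)$ for some $n$. After shrinking, the $n$-th power of the Frobenius of $X$ factors as $f\circ h$, with $h:X\to X'$ semilinear. Then $\E\simeq (F^n)^*\E=h^*f^*\E$ is overconvergent.
\end{proof}

\subsection{Domination by a variety with small boundary}

The next statement is purely geometric. It reduces property (C) to the situation of Corollary \ref{small}.

\begin{prop}\label{dominate}
Let $X$ be a variety with property \textnormal{(C)}. There exist a normal projective variety $W$, a smooth open subset $W^\circ\subset W$ whose complement has codimension at least two, and a dominant morphism $W^\circ\to X$.
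\end{prop}

\begin{proof}
The data $(C,e,\sigma)$ are defined over a finitely generated subextension $L$ of $\Omega/k$. From now on, $C$ is a smooth projective geometrically connected curve over $L$, and $\sigma\in C(L)$. We view $k(X)$ as a subfield of $L(C)$ by means of $e$.

Let $\overline T$ be a normal projective variety with function field $L$. Over some dense open subset $T\subset\overline T$, the curve $C$ extends to a proper $T$-scheme $\mathcal C$, and $e$ extends to a morphism $\mathcal C\to X$. Let $D_1,\dots,D_r$ be the prime divisors of $\overline T$ which do not meet $T$, and let $v_1,\dots,v_r$ be their normalized valuations on $L$.

By Riemann--Roch, there is a nonconstant function $t\in L(C)$ whose only pole is $\sigma$. Let $n$ be its degree, and put $s=1/t$.

\medskip
\noindent\textbf{Claim.} \textsl{There is an integer $N\geq 1$ with the following property. If $v$ is a real valuation of $L(C)$ which extends one of the $v_i$, and if $v(s)\geq N$, then $\Spec L(C)\to X$ extends to the valuation ring $\Oc_v$.}
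\medskip

It suffices to treat one index $i$. Since the closure of $e(\sigma)$ is proper, the morphism $e\circ\sigma:\Spec L\to X$ extends to $\Spec\Oc_{v_i}$. Its image lies in an affine open subset $\Spec k[a_1,\dots,a_m]$ of $X$. Each $a_j$ is then regular at $\sigma$, and $a_j(\sigma)\in\Oc_{v_i}$.

As $\sigma$ is the only zero of $s$, the ring $\Oc_{C,\sigma}$ is free of rank $n$ over $L[s]_{(s)}$. Let $\chi_j(\lambda)$ be the characteristic polynomial of multiplication by $a_j$ on this module. The ring $\Oc_{C,\sigma}/(s)$ is artinian local with residue field $L$, so
\[
\chi_j(\lambda)\equiv(\lambda-a_j(\sigma))^n\pmod s.
\]
Every coefficient of $\chi_j$ can therefore be written $P(s)/Q(s)$, with $P,Q\in L[s]$, $Q(0)=1$ and $P(0)\in\Oc_{v_i}$. Choose $N$ such that $N+v_i(b)>0$ for all coefficients $b$ of these finitely many polynomials $P$ and $Q$.

If $v$ extends $v_i$ and $v(s)\geq N$, then $v(Q(s))=0$ and $v(P(s))\geq 0$. Thus the monic polynomial $\chi_j$ has coefficients in $\Oc_v$. Since $\chi_j(a_j)=0$, we get $a_j\in\Oc_v$ for every $j$. This proves the claim.

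\medskip
Choose $c\in L^\times$ with $v_i(c)\geq 1$ for all $i$, and put $u=c^Nt$. Identify $L(u)$ with the function field of $\overline T\times\PP^1$, and let $W$ be the normalization of $\overline T\times\PP^1$ in $L(C)$. It is a normal projective variety. We show that the dominant rational map $W\dashrightarrow X$ is defined at every point $w$ of codimension one.

Suppose first that $w$ lies above $T$. Since $\mathcal C\to T$ is proper, the valuative criterion gives a morphism $\Spec\Oc_{W,w}\to\mathcal C$, which we compose with $\mathcal C\to X$.

Otherwise, the image of $w$ in $\overline T\times\PP^1$ is a point of codimension one which does not lie above $T$. It is therefore the generic point of some $D_i\times\PP^1$, where $u$ is a unit. Let $v$ be the valuation of $w$, scaled so that it extends $v_i$. From $s=c^N/u$ we get $v(s)=Nv_i(c)\geq N$, and the claim applies.

Finally, $W$ is smooth in codimension one because $k$ is perfect. We take for $W^\circ$ the smooth locus of the domain of definition of $W\dashrightarrow X$.
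\end{proof}

\subsection{Automatic overconvergence}

\begin{thm}\label{curves}
Let $X$ be a variety with property \textnormal{(C)}, possibly singular. Then $\FI^\dagger(X)\to\FI(X)$ is an equivalence of categories.
\end{thm}

\begin{proof}
Assume first that $X$ is smooth. The functor is fully faithful by (F3). Let $\E\in\FI(X)$, and let $W^\circ\to X$ be as in Proposition \ref{dominate}. The inverse image of $\E$ on $W^\circ$ is overconvergent by Corollary \ref{small}. Hence $\E$ is overconvergent by Lemma \ref{descent}.

For the general case, we use that proper surjective morphisms are of effective descent for convergent isocrystals \cite{Og} and for overconvergent isocrystals \cite{Laz}.

Let $S$ be any separated $k$-scheme of finite type. By \cite{dJ}, there are proper surjective morphisms $S_0\to S$ and $S_1\to S_0\times_SS_0$ with $S_0$ and $S_1$ smooth. By descent, in both theories, a morphism over $S$ is a morphism over $S_0$ whose two inverse images on $S_1$ agree. So (F3) implies that $\FI^\dagger(S)\to\FI(S)$ is fully faithful.

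Now let $\E\in\FI(X)$, and let $X_0\to X$ be an alteration with $X_0$ smooth. By Lemma \ref{stab}(b) and the smooth case, the inverse image of $\E$ comes from some $\E_0\in\FI^\dagger(X_0)$. By full faithfulness on $X_0\times_XX_0$ and on the triple product, the descent datum of $\E$ lifts to a descent datum on $\E_0$. It is effective, and the descended object restricts to $\E$.
\end{proof}

\begin{cor}\label{moduli}
Let $n\geq 3$ be prime to $p$, and assume that $k$ contains the $n$-th roots of unity. Let $S$ be a connected component of $\mathcal A_g[n]$ with $g\geq 2$, or of $\mathcal M_g[n]$ with $g\geq 3$. Let $X$ be a variety with a proper surjective morphism to $S$. Then every convergent $F$-isocrystal on $X$ is overconvergent.
\end{cor}

\begin{proof}
By Lemma \ref{stab} and Theorem \ref{curves}, it suffices that $S$ have a projective compactification with boundary of codimension at least two. This is classical.

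For $\mathcal A_g[n]$, the minimal compactification $\mathcal A_g[n]^*$ is projective, and its boundary has codimension $g$ \cite[Chapter V, \S 2]{FC}.

For $\mathcal M_g[n]$, let $Y$ be the normalization in $k(S)$ of the closure of the Torelli image in $\mathcal A_g[n]^*$. The Torelli morphism is quasi-finite, so $S$ is open in $Y$ by Zariski's main theorem. The complement comes from singular stable curves. Up to finitely many choices, the image of such a curve depends only on the Jacobian of its normalization. These Jacobians form families of dimension at most $3g-5$, the maximum being reached for two components of genera $1$ and $g-1$. Since $\dim S=3g-3$, the result follows.
\end{proof}

Besides $S$ itself, the corollary covers the fiber powers of the universal curve and of the universal abelian variety, and all finite covers of $S$, ramified or not.

\section{Newton polygons and other applications}\label{s3}

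We recall two properties of Newton polygons on a smooth variety \cite{Katz}, \cite[\S\S 3--4]{K22}. First, under specialization the polygon rises and keeps its endpoints, and the locus where it differs from the generic polygon is closed. Second, a convergent $F$-isocrystal with constant polygon has a filtration by convergent subobjects whose graded pieces are isoclinic.

\begin{thm}\label{newton}
Let $g:X\to Y$ be a proper, surjective and generically finite morphism of varieties, with $X$ smooth. Let $\E\in\FI(X)$, and let $J\subset X$ be the locus where the Newton polygon of $\E$ differs from the generic one. Then every irreducible component of $g(J)$ has codimension one in $Y$.
\end{thm}

\begin{proof}
Remove from $Y$ the components of $g(J)$ of codimension one. We may thus assume that $Z=g(J)$ has codimension at least two, and we must prove that $J$ is empty. By Stein factorization, we may also assume that $g$ is birational.

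Put $U=X\setminus J$, and let $\E_1\subset\dots\subset\E_m=\E|_U$ be the slope filtration. Each $\E_i$ is overconvergent on $g^{-1}(Y\setminus Z)$, which is an open subset of $U$. By Lemma \ref{formal}(c), it is overconvergent on $Y\setminus Z$. By Proposition \ref{key}, it is overconvergent on $Y$, and hence on $X$.

By Lemma \ref{formal}(a) and (F3), the filtration therefore lifts to $\FI(U,X)$. By (F5), it extends to a filtration of $\E$ on $X$. Each graded piece has a straight line as its generic polygon. A convex polygon lying on or above a line, with the same endpoints, is that line. So the polygons of the graded pieces are constant, and so is that of $\E$.
\end{proof}

\begin{rema}
Let $X$ be a smooth projective surface over $\overline{\mathbb F}_p$. A connected curve in $X$ with negative definite intersection matrix can be contracted to a point of a projective surface \cite{Art}. Theorem \ref{newton} shows that such a curve is never a connected component of $J$.
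\end{rema}

The results of sections \ref{s1} and \ref{s2} make the main theorems on overconvergent objects available for convergent ones. We give a local and a global instance.

\begin{cor}\label{local}
Let $X$ be a smooth open subset of a variety $Y$, whose complement $Z$ has codimension at least two.
\begin{enumerate}
\item[(a)] Let $\E\in\FI(X)$, for instance the Dieudonn\'e isocrystal of a $p$-divisible group on $X$. There is an alteration $f:Y'\to Y$, with $Y'$ smooth and $f^{-1}(Z)$ a simple normal crossings divisor, such that $f^*\E$ extends to a convergent log $F$-isocrystal with nilpotent residues.
\item[(b)] Let $\rho:\pi_1(X)\to\mathrm{GL}_r(\Q_p)$ be a continuous representation. Let $\gamma:C\to Y$ be a morphism from a smooth curve, whose image meets $X$. Then $\gamma^*\rho$ has finite local monodromy at every point of $\gamma^{-1}(Z)$.
\end{enumerate}
\end{cor}

\begin{proof}
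Assertion (a) holds for every object of $\FI(X,Y)$, by Kedlaya's semistable reduction theorem \cite{K11}. So it follows from Corollary \ref{small}.

For (b), the representation $\rho$ corresponds to a unit-root object of $\FI(X)$ \cite{Cr}. By Corollary \ref{small}, its inverse image on $\gamma^{-1}(X)$ is overconvergent along $\gamma^{-1}(Z)$. On a curve, a unit-root $F$-isocrystal which is overconvergent at a point has finite local monodromy there \cite{Ts98}.
\end{proof}

\begin{cor}
Let $k$ be finite, and let $X$ be a smooth geometrically connected variety with property \textnormal{(C)}.
\begin{enumerate}
\item[(a)] The $L$-function of every convergent $F$-isocrystal on $X$ is a rational function.
\item[(b)] Let $\E$ be an irreducible object of $\FI(X)\otimes\overline\Q_p$ whose determinant has finite order. Its Frobenius eigenvalues at closed points are algebraic numbers, all of whose complex absolute values are $1$. For every prime $\ell\neq p$ and every isomorphism $\overline\Q_p\simeq\overline\Q_\ell$, there is a lisse $\overline\Q_\ell$-sheaf on $X$ with the same characteristic polynomials of Frobenius as $\E$.
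\end{enumerate}
\end{cor}

\begin{proof}
The equivalence of Theorem \ref{curves} is $\Q_p$-linear and compatible with tensor products, so it persists after extension of coefficients. For overconvergent objects, (a) follows from the trace formula \cite{ELS} and the finiteness of rigid cohomology \cite{K06}, and (b) is proved in \cite{AE} and \cite{Kc}.
\end{proof}

Some hypothesis on $X$ is needed in (a): in general, the $L$-function of a convergent $F$-isocrystal need not even be $p$-adically meromorphic \cite{Wan}.

\section{Examples}\label{s4}

\subsection{Varieties with a nonconstant function}

\begin{prop}\label{sharp}
Let $X$ be a smooth variety with a dominant morphism to $\A^1$. Then $X$ carries a convergent $F$-isocrystal of rank one which is not overconvergent.
\end{prop}

\begin{proof}
The Artin--Schreier--Witt equation $F(y)-y=(x,0,0,\dots)$ defines a $\Z_p$-cover of $\A^1$ which is totally ramified at infinity. Choose a continuous embedding of $\Z_p$ in $\Z_p^\times$. We obtain a character of $\pi_1(\A^1)$ with infinite local monodromy. By \cite{Ts98}, the corresponding unit-root $F$-isocrystal is not overconvergent. By Lemma \ref{descent}, neither is its inverse image on $X$.
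\end{proof}

The schemes $\mathcal A_1[n]$ and $\mathcal M_2[n]$ are affine. The bounds on $g$ in Corollary \ref{moduli} are therefore sharp. Also, $\A^1\times\PP^1$ is covered by complete curves, and the proposition applies to it. So the condition on $\sigma$ in Definition \ref{defC} cannot be dropped.

\subsection{A wild quotient singularity}

Let $m\geq 2$ be prime to $p$, and let $C$ be the smooth projective curve with affine equation
\[
y^p-y=x^m .
\]
The group $G=\Z/p\Z$ acts by $y\mapsto y+1$, and its only fixed point is the point $\infty$ at infinity. Let $G$ act diagonally on $C\times C$, and put
\[
Y=(C\times C)/G,\qquad X=Y\setminus\{z\},
\]
where $z$ is the image of $(\infty,\infty)$. The surface $Y$ is normal and projective. The quotient map $q$ is an \'etale $G$-torsor over $X$, so $X$ is smooth. By Corollary \ref{small}, all convergent $F$-isocrystals on $X$ are overconvergent.

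They need not extend across $z$. Consider the unit-root object $\E=q_*\Oc$. The diagonal of $C\times C$ induces a morphism $\gamma:\PP^1=C/G\to Y$ with $\gamma^{-1}(X)=\A^1$. The inverse image of the torsor $q$ on $\A^1$ is the cover $y^p-y=x^m$, which is totally and wildly ramified at infinity. If $\E$ extended to a convergent $F$-isocrystal on $Y$, then $\gamma^*\E$ would extend to $\PP^1$. The extension would be unit-root by specialization, and the cover would be unramified by \cite{Cr}, a contradiction.

At a smooth point, Theorem \ref{shiho} gives both overconvergence and extension. At a singular point, only overconvergence survives, and the finite local monodromy in Corollary \ref{local}(b) can be wild.

\end{document}
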